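\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{claim}{Claim}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Dense point sets with more halving lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large even $n$ we construct a dense set of $n$ points in the plane with at least $n^{1+1/(\log\log n)^4}$ halving lines. The best previous bound was $ne^{\Omega(\sqrt{\log n})}$, both for dense sets (Kov\'acs and T\'oth) and for arbitrary sets (T\'oth, Nivasch). The density constant can be any number above the packing threshold.

In $\R^d$ we obtain dense sets with $n^{d-1+1/(\log\log n)^4}$ halving hyperplanes. For pseudolines the method gives a polynomial gain: the middle level of an arrangement of $n$ pseudolines can have $n^{1+c}$ vertices, where $c>0$ is an absolute constant.
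\end{abstract}

\section{Introduction}

Consider $n$ points in the plane in {\em general position}, meaning that no three are collinear. A line through two of them is a {\em halving line} if each of its open sides contains $(n-2)/2$ of the others. We write $f(n)$ for the largest possible number of halving lines.

Lov\'asz \cite{L71} and Erd\H os, Lov\'asz, Simmons and Straus \cite{ELSS73} showed that $f(n)$ lies between $\Omega(n\log n)$ and $O(n^{3/2})$. The latter authors conjectured that $f(n)=O(n^{1+\varepsilon})$ for every $\varepsilon>0$. Dey \cite{D98} lowered the upper bound to $O(n^{4/3})$, and a recent preprint of OpenAI \cite{O26} gives $O(n^{4/3-\varepsilon})$ for some $\varepsilon>0$. In the other direction, T\'oth \cite{T01} proved $f(n)\ge ne^{\Omega(\sqrt{\log n})}$. Nivasch \cite{N08} found a simpler construction with a better constant in the exponent. As far as we know, this has remained the best lower bound.

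A set of $n$ points in $\R^d$ is {\em $\gamma$-dense} if its diameter is at most $\gamma n^{1/d}$ times its smallest distance. In the plane, large $\gamma$-dense sets do not exist for $\gamma<\sqrt{2\sqrt3/\pi}$. Edelsbrunner, Valtr and Welzl \cite{EVW97} found dense sets with $\Omega(n\log n)$ halving lines. They also proved the upper bound $O(\gamma\sqrt n f(3\gamma\sqrt n))$, which is $O(n^{7/6-\varepsilon/2})$ for fixed $\gamma$ by \cite{O26}. Kov\'acs and T\'oth \cite{KT20} constructed $4$-dense sets with $ne^{\Omega(\sqrt{\log n})}$ halving lines. We improve their bound, and with it the lower bound for $f(n)$. Logarithms are natural unless a base is shown.

\head{Theorem 1.} {\em Let $\gamma>\sqrt{2\sqrt3/\pi}$. For every sufficiently large even $n$, there is a $\gamma$-dense set of $n$ points in the plane, in general position, with at least
$$n^{1+1/(\log\log n)^4}$$
halving lines.}

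\medskip

In particular, $f(n)$ eventually exceeds $ne^{(\log n)^{1-\varepsilon}}$ for every $\varepsilon>0$.

In $\R^d$, general position means that no hyperplane contains $d+1$ of the points. A {\em halving hyperplane} contains $d$ of the points and splits the rest equally. The known lower bound is $n^{d-1}e^{\Omega(\sqrt{\log n})}$, due to T\'oth \cite{T01} for arbitrary sets and to Kov\'acs and T\'oth \cite{KT20} for dense sets. Let $\Delta_d$ be the sphere packing density of $\R^d$, so that $\Delta_2^{-1/2}=\sqrt{2\sqrt3/\pi}$.

\head{Theorem 2.} {\em Let $d\ge3$ and $\gamma>\Delta_d^{-1/d}$. For every sufficiently large $n\equiv d\pmod 2$, there is a $\gamma$-dense set of $n$ points in $\R^d$, in general position, with at least $n^{d-1+1/(\log\log n)^4}$ halving hyperplanes.}

\medskip

Theorem 1 does not disprove the conjecture of Erd\H os, Lov\'asz, Simmons and Straus, and we have not been able to decide it. We do disprove its analogue for pseudolines. Halving lines are dual to {\em middle vertices} in an arrangement of $n$ lines, that is, vertices with exactly $(n-2)/2$ lines strictly below them. An arrangement of pseudolines has $O(n^{4/3})$ middle vertices \cite{TT03}, and the known lower bound is again $ne^{\Omega(\sqrt{\log n})}$ \cite{KPP82,T01}.

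\head{Theorem 3.} {\em There is a $c>0$ such that, for every sufficiently large even $n$, some simple arrangement of $n$ pseudolines has at least $n^{1+c}$ middle vertices.}

\medskip

In dual language, T\'oth and Nivasch replace every line by a bundle of parallel lines and add a new line near each middle vertex. This roughly doubles the ratio of vertices to lines. We keep their bundles, but insert at each vertex a whole grid of copies of a second arrangement, so that the two ratios are multiplied. Few new lines are needed, because each of them serves many copies. The grid is the one in Elekes's construction for point-line incidences \cite{E02}. Reusing lines across translated copies is also the idea behind the long monotone paths of Balogh et al.\ \cite{B04}.

Section 2 describes this product and Section 3 iterates it. Sections 4 and 5 make the resulting set dense. They adapt the placement of flattened copies around the origin from \cite{EVW97,KT20}, and the use of residue classes and blocks from \cite{KT20}. The last section treats pseudolines.

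\section{First construction}

We use the duality that takes the point $(a,b)$ to the line $y=ax+b$. In Sections 2 and 3 the {\em distance} of a point from a line is the vertical distance. A family of lines may contain a line several times.

\head{Definition 1.} A {\em scheme} $G$ consists of the following.
\begin{itemize}
\item A finite family $L$ of {\em main lines}, each colored red or blue, and a finite family $D$ of {\em spare lines}.
\item A nonempty set $V$ of {\em marks}. A mark $v$ is the intersection of a blue main line, of slope $a_v$, and a red main line, of slope $a_v+g_v$. We call $g_v$ the {\em gap} of $v$.
\item A positive integer $H$ (the {\em denominator}), a number $\eta>0$ (the {\em tolerance}), a number $g>0$, and an interval $W=[\beta-w,\beta+w]\subset[1/3,2/3]$. We put $\sigma=gw$.
\end{itemize}
The {\em box} $B_v$ is the parallelogram of points at distance at most $\eta$ from both lines defining $v$. The {\em wedge} of $v$ is the set of all lines that meet $B_v$ and have slope in $a_v+g_vW$. Its {\em central line} passes through $v$ with slope $a_v+\beta g_v$. We require four conditions.
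\begin{enumerate}
\item[(S1)] The main and spare lines have slopes in $[0,1]\cap H^{-1}\Z$ and meet the square $[-1,1]^2$. This square contains all boxes. Moreover, $g\le g_v\le2g$ for all $v$, and $\sigma\ge1/H$.
\item[(S2)] Every main or spare line, except the two defining $v$, has distance more than $\eta$ from every point of $B_v$.
\item[(S3)] If $u\ne v$, then no line in the wedge of $u$ meets $B_v$. By connectedness, the whole wedge then passes above $B_v$ or below it.
\item[(S4)] Let $\lambda(v)$ be the number of main lines strictly below $v$. Let $\lambda^*(v)$ be the total number of spare lines and central lines strictly below $v$. Both $\lambda$ and $\lambda^*$ are constant on $V$.
\end{enumerate}
The scheme has {\em ratio} $r$ if $|V|\ge r|L|$, and {\em load} $K$ if $|V|+|D|\le K|V|$.

\medskip

A wedge is room reserved for lines to be inserted later, and the spare lines show how to keep those lines in balance.

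We may always decrease $\eta$, or replace $H$ by a multiple. We may also {\em discard} a mark $u$: remove it from $V$, and add to $D$ a line through $u$ that lies in its wedge and has slope in $H^{-1}\Z$. Such a line exists because $\sigma\ge1/H$. It satisfies (S2), since its vertical translates by at most $\eta$ are in the wedge of $u$. Discarding preserves (S4) and the number $|V|+|D|$.

\head{Lemma 1.} {\em There is a scheme of ratio $128$ whose denominator is a power of $2$.}

\head{Proof of Lemma 1.} By \cite[Theorem 1]{KT20}, for every even $n$ there is a $4$-dense set of $n$ points with $ne^{\Omega(\sqrt{\log n})}$ halving lines. Choose the $x$-axis so that at least half of the halving segments make an angle less than $\pi/3$ with it. Perturb the points so that their $x$-coordinates are distinct dyadic rationals.

The horizontal lengths of these segments differ by factors $O(\sqrt n)$, so an $\Omega(1/\log n)$ fraction of them lie in a single interval $[g,2g]$. By random coloring, we can arrange that a quarter of the latter segments have a blue left end and a red right end. Fix $n$ so large that at least $128n$ segments remain. Dualizing gives $L$ and $V$, with $\lambda$ constant.

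The marks have distinct $x$-coordinates, since of two marks on a vertical line the upper one has more lines below it. Choose $\beta\in(1/3,2/3)$ so that no central line contains a second mark. If $M$ is a large power of $2$, then any two consecutive marks can be separated by a line of slope $M$, and by a line of slope $-M$, that has all earlier marks on one side and all later marks on the other. Using such lines as spare lines, we make $\lambda^*$ constant.

Take $M$ larger than the absolute values of all other slopes, and apply the map $(x,y)\mapsto c\,(x,(y+Mx)/(2M))$ with a small $c>0$, rescaling $g$ accordingly. Finally, take $w$ and $\eta$ small and $H$ large. \hfill$\Box$

\medskip

The next lemma is the main step. Unindexed parameters belong to $G$, and parameters with index $1$ belong to $G_1$.

\head{Lemma 2.} {\em Let $G$ and $G_1$ be schemes, where $r_1$ and $K_1$ are positive integers. Let $P\ge1000$ be an integer, and suppose that
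\begin{equation}\label{hyp}
g^2H\le1,\qquad K\le r_1K_1\le P,\qquad \sigma_1H_1\ge P^9H/\eta .
\end{equation}
Then there is a scheme $G_1*G$ of denominator $H_1$, ratio $r_1r/64$ and load $64K_1$, whose remaining parameters satisfy
$$\eta'\ge\frac{\eta_1w_1\eta}{P^9H},\qquad w'\ge\frac1{P^3H},\qquad g'\le\sigma_1,\qquad \frac{\sigma_1}{P^7H}\le\sigma'\le\frac{\sigma_1}{H}.$$}

\head{Proof of Lemma 2.} Let $m=|V|$, and set
$$A=r_1K_1,\qquad \theta=\frac1{P^3},\qquad \delta=\frac1{P^4H},\qquad w'=\frac1{P^3Hg}.$$
By (S1), $1/(P^3H)\le w'\le w/P^3$. In Steps 1--4 we turn $G$ into a gadget. In Step 5 we insert the gadget at every mark of $G_1$.

\head{Step 1: narrowing the wedges.} Write $\|y\|$ for the distance from $y$ to the nearest integer. Call $y$ {\em bad} if $\|hy\|<1/(10P)$ for some $h\in\{1,\dots,P\}$. The bad numbers form a $1$-periodic set of density at most $1/5$.

Choose $\beta'$ uniformly in $[\beta-w/2,\beta+w/2]$. For each mark $v$, the number $H(a_v+\beta'g_v)$ is uniform in an interval of length at least $1$, so it is bad with probability at most $2/5$. Fix $\beta'$ so that this number is bad for at most half of the marks, and discard those marks. From now on,
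$$|V|\ge m/2,\qquad |L|\le m/r,\qquad |D|\le Am.$$
Let $W'=[\beta'-w',\beta'+w']$ and $W^+=[\beta'-5w',\beta'+5w']\subset W$. Since $PH\cdot2g\cdot5w'=10/P^2$, we have
\begin{equation}\label{good}
\|hHa\|\ge\frac1{20P}\qquad\text{for } v\in V,\ \ a\in a_v+g_vW^+,\ \ 1\le h\le P.
\end{equation}
For the moment we define wedges by means of $W^+$. This preserves (S3) and (S4).

\head{Step 2: the grid.} For integers $0\le i<A$ and $0\le j<AH$, the {\em copy} $(i,j)$ is the image of $G$ under $z\mapsto\delta z+(i,j/H)$. Its boxes lie in the square $Q_{ij}=(i,j/H)+[-\delta,\delta]^2$.

For each main or spare line $\ell:y=ax+b$ of $G$, take the $2AH$ lines
$$\ell_c:\ y=ax+\delta b+c/H,\qquad c\in\Z,\ \ -AH\le c<AH,$$
with the same type and color as $\ell$. We call them the {\em inner lines}. The image of $\ell$ in copy $(i,j)$ is $\ell_c$ with $c=j-aHi$, which is an integer in the given range.

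The grid has $N=A^2H|V|$ marks, $I=2AH|L|$ main lines and $J=2AH|D|$ spare lines. Put $T=3A^2H|L|$ and $T^*=9AN$. Then
\begin{equation}\label{counts}
I\le\frac{4N}{rA},\qquad J\le4N,\qquad T\le\frac{6N}{r}.
\end{equation}

\begin{claim}\label{grid}
The grid satisfies (S2) and (S3) with tolerance $\delta\eta$. The functions $\lambda$ and $\lambda^*$ are constant on the marks of each copy. As we go through the copies in lexicographic order, their total variations are at most $T$ and $T^*$, respectively.
\end{claim}

\begin{proof}
If $c\ne j-aHi$, then $\ell_c$ is a vertical translate, by at least $1/H$, of a line meeting $Q_{ij}$. So its distance from $Q_{ij}$ is at least $1/H-4\delta>\delta\eta$. This gives (S2).

If a line of slope $a\in[0,1]$ meets both $Q_{ij}$ and $Q_{i'j'}$, then
$$|(i'-i)Ha-(j'-j)|\le4\delta H=4/P^4.$$
For a line in a wedge, (\ref{good}) forces $i'=i$, and then $j'=j$. Thus a wedge misses the squares of all other copies. This gives (S3). Since $G$ satisfies (S4), it also follows that $\lambda$ and $\lambda^*$ are constant on each copy.

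To compare copies $(i,j)$ and $(i,j+1)$, use two corresponding marks. They differ by the vector $(0,1/H)$. In a family of parallel lines with vertical spacing $1/H$, the numbers of lines strictly below these marks differ by at most $1$. The main lines form $|L|$ such families, the spare lines form $|D|$, and the central lines form $A|V|$. So $\lambda$ changes by at most $|L|$, and $\lambda^*$ by at most $2Am$. There are fewer than $A^2H$ steps of this kind.

In each of the $A-1$ steps from one column to the next, the changes are at most $I$ and $J+N$. Hence the total variations are at most $A^2H|L|+AI=T$ and $2A^3Hm+5AN\le T^*$.
\end{proof}

\head{Step 3: balancing the grid.} Apply the shear $(x,y)\mapsto(x+\theta y,y)$. A line of slope $a\in[0,1]$ gets slope $\mu(a)=a/(1+\theta a)$. Its sides are preserved, and distances from it are divided by $1+\theta a\in[1,2]$. So Claim \ref{grid} remains true with tolerance $\eta_0=\delta\eta/2$, if the wedge of a copy of $v$ is defined by the slope interval $\mu(a_v+g_vW^+)$. All inner lines meet the $y$-axis inside the square $Z=[-2P,2P]^2$, and all boxes lie in the interior of $Z$.

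The centers of the copies are now $(i+\theta j/H,\,j/H)$. In lexicographic order, their $x$-coordinates increase by at least $\theta/H=P\delta$ at each step. Join the point $(-1,0)$ and the centers, in this order, by a polygonal path. All its slopes have absolute value at most $P^3$.

Let $M=6P^3/w_1$. A {\em cut} is a line through $(-1,0)$, or through the midpoint of two consecutive centers, that has slope $M(1-\beta_1)$ (a {\em rising} cut) or $-M\beta_1$ (a {\em falling} cut). Both slopes have absolute value between $2P^3$ and $M$.

Let $p$ be the point defining a cut, and let $\xi\ge P\delta/2$ be the horizontal distance from $p$ to the center of some copy. The sheared square of this copy extends at most $2\delta$ horizontally and $\delta$ vertically from its center. So its distance from the cut is at least
$$2P^3(\xi-2\delta)-P^3\xi-\delta\ \ge\ P^3\xi/2\ \ge\ \frac1{4H}>\eta_0 .$$
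A rising cut lies below the copies to the left of $p$ and above those to the right. For a falling cut the opposite holds.

Thus an increase of $\lambda$ between two consecutive copies can be cancelled by the same number of rising cuts, and a decrease by falling cuts. By Claim \ref{grid}, adding at most $T$ main cuts makes $\lambda$ constant. Similarly, adding at most $T^*$ spare cuts makes $\lambda^*$ constant. Add further cuts through $(-1,0)$ until there are exactly $T$ main cuts and $T^*$ spare cuts of each of the two slopes.

The resulting configuration is the {\em gadget}. It satisfies (S2)--(S4) with tolerance $\eta_0$.

\head{Step 4: perturbing the slopes.} We will have to round the slopes of the inner lines. Let $\epsilon=6\eta/(P^6H)$. Note that $\epsilon\le gw'\le g/10$.

\begin{claim}\label{perturb}
Change the slope of each inner line by at most $\epsilon$, keeping its intersection with the $y$-axis fixed, and let the marks move with their defining lines. The perturbed gadget satisfies (S2)--(S4) with tolerance $\eta_0/4$ and interval $W'$. Its boxes lie in $Z$, and its gaps lie in $[g/2,4g]$.
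\end{claim}

\begin{proof}
Within $Z$, each line moves by at most $2P\epsilon\le\eta_0/4$. So the part of a new box inside $Z$ is contained in the old box, which lies in the interior of $Z$. The new box is convex and contains the old mark. Therefore it lies entirely in the old box. The other lines stay on the same side of it, at distance more than $3\eta_0/4$.

Consider a copy of a mark $v$, and let $\hat a$ and $\hat a+\hat g$ be the perturbed slopes of its two lines. On $[0,1]$ we have $0.9\le\mu'\le1$ and $|\mu''|\le2\theta$. The first of these gives $g/2\le\hat g\le4g$.

For $\tau\in W'$, the slope $\hat a+\tau\hat g$ is within $\epsilon$ of $(1-\tau)\mu(a_v)+\tau\mu(a_v+g_v)$. By (\ref{hyp}), the latter number differs from $\mu(a_v+\tau g_v)$ by at most
$$\theta g_v^2/4\le\theta g^2\le\theta/H=gw'.$$
The total error is at most $2gw'$, so $\hat a+\tau\hat g=\mu(a_v+\tau'g_v)$ for some $\tau'$ with $|\tau'-\tau|\le4w'$. In particular $\tau'\in W^+$. Hence every new wedge is contained in the old one, and (S3) and (S4) follow.
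\end{proof}

\head{Step 5: inserting the gadget.} Let $\rho=\eta_1/(8PM)$. For a mark $u=(x_u,y_u)$ of $G_1$, define
$$\varphi_u(X,Y)=\Big(x_u+\frac{\rho M}{g_u}X,\ \ y_u+(a_u+\beta_1g_u)\frac{\rho M}{g_u}X+\rho Y\Big).$$
This map preserves the relations ``above'' and ``below'', and multiplies distances from lines by $\rho$. It takes slope $a$ to $a_u+g_u(\beta_1+a/M)$. We use three consequences.

\begin{enumerate}
\item[(a)] A rising (falling) cut with intercept $c$ goes to the red (blue) line of $u$, translated vertically by $\rho c$. This amount does not depend on $u$. Since $|c|\le4PM$, it is at most $\eta_1/2$ in absolute value.
\item[(b)] Every point of $\varphi_u(Z)$ is within $4PM\rho=\eta_1/2$ of both lines of $u$. In particular, $\varphi_u(Z)\subset B_u$.
\item[(c)] A line that meets $Z$ and has slope in $[-2,2]$ goes into the wedge of $u$, because $2/M\le w_1$. By (b), its image stays in that wedge after any vertical translation by at most $\eta_1/2$.
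\end{enumerate}

By (\ref{hyp}), $M/(g_uH_1)\le6P^3/(\sigma_1H_1)\le\epsilon$. So for each $u$ we can perturb the gadget as in Claim \ref{perturb} in such a way that the images of its inner lines under $\varphi_u$ have slopes in $H_1^{-1}\Z$. The cuts are not perturbed. Now form a new configuration as follows.

\begin{itemize}
\item For each mark $u$ of $G_1$, take the images under $\varphi_u$ of the $N$ marks, $I$ inner main lines and $J$ inner spare lines of its perturbed gadget, with their colors.
\item Replace each red main line of $G_1$ by $T$ main and $T^*$ spare lines, namely its vertical translates by $\rho c$, where $c$ runs through the intercepts of the rising cuts. Treat the blue main lines in the same way, using the falling cuts.
\item Replace each spare line of $G_1$ by $I$ main copies and $J+N$ spare copies of itself.
\end{itemize}

The main lines in the last two items are colored arbitrarily. We use tolerance $\rho\eta_0/4$ and interval $W'$. By (a), the lines replacing the two lines of $u$ are exactly the images of the cuts. So the new configuration contains a complete perturbed gadget at $u$.

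Let $v$ be a mark of the gadget at $u$. By (b), its box lies in $B_u$. Claim \ref{perturb} gives (S2) and (S3) within this gadget. A line replacing any other line of $G_1$ has distance more than $\eta_1/2$ from $B_u$, by (a) and (S2) for $G_1$. The same holds for the inner lines and the wedges of the gadget at any $u'\ne u$, by (c) and (S3) for $G_1$. They pass $B_u$ on the same side as the wedge of $u'$. Since $\rho\eta_0/4\le\eta_1/2$, conditions (S2) and (S3) hold.

Let $\lambda_1,\lambda_1^*$ be the constants in (S4) for $G_1$. Let $\lambda_0,\lambda_0^*$ be those for the gadget, which do not depend on the perturbation. Then
$$\lambda(v)=\lambda_0+T\lambda_1+I\lambda_1^*,\qquad \lambda^*(v)=\lambda_0^*+T^*\lambda_1+(J+N)\lambda_1^* .$$
So (S4) holds as well.

\head{Step 6: the parameters.} All slopes lie in $[0,1]\cap H_1^{-1}\Z$. The square $[-2,2]^2$ contains all boxes and meets all lines. After scaling the plane by $1/2$, this is true of $[-1,1]^2$, and the tolerance is
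$$\eta'=\frac{\rho\eta_0}{8}=\frac{\eta_1w_1\eta}{768P^8H}\ge\frac{\eta_1w_1\eta}{P^9H}.$$

The gaps lie in $[g_1g/(2M),\,8g_1g/M]$. So at least a quarter of them lie in one interval $[g',2g']$, where $g_1g/(2M)\le g'\le4g_1g/M$. Every $g'$ in this range satisfies $g'\le\sigma_1$ and
$$\frac{\sigma_1}{12P^6H}\le g'w'\le\frac{2\sigma_1}{3P^6H}.$$
The left side is at least $1/H_1$ by (\ref{hyp}). We can therefore discard the marks whose gaps are outside $[g',2g']$. This gives (S1) and the stated bounds on $\sigma'$.

Let $m_1=|V_1|$. At least $m_1N/4$ marks remain. By (\ref{counts}) and $A=r_1K_1$, the number of main lines is
$$|L_1|T+(m_1+|D_1|)I\le m_1N\Big(\frac6{r_1r}+\frac{4K_1}{rA}\Big)=\frac{10\,m_1N}{r_1r}.$$
The number of marks plus the number of spare lines is
$$|L_1|T^*+(m_1+|D_1|)(J+N)\le m_1N\Big(\frac{9A}{r_1}+5K_1\Big)=14K_1m_1N.$$
Hence the scheme has ratio $r_1r/64$ and load $64K_1$. \hfill$\Box$

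\section{Second construction}

The last condition in (\ref{hyp}) demands a large denominator, but the product does not increase it. So one choice of denominator serves for many successive products, and this keeps the cost of the iteration low.

\head{Lemma 3.} {\em For every sufficiently large integer $k$, there are integers $q\le Q$ with $q$ even and
$$\log Q=O\Big(k\Big(\frac{\log k}{\log\log k}\Big)^4\Big),$$
and a planar set of $q$ points in general position, such that

\noindent(a) the set has at least $2^kq$ halving lines;

\noindent(b) its $x$-coordinates are integers in $[0,Q]$, pairwise incongruent modulo $q$.}

\head{Proof of Lemma 3.} Let the scheme of Lemma 1 have denominator $H_*$ and integer load $K_0$. Put
$$s=\Big\lceil\frac{\log k}{\log\log k}\Big\rceil,\qquad t=s^2,\qquad b=s^2+9s,\qquad P_i=2^{8tb^i},\qquad H_i=P_i^s.$$
As $k$ is large, we have $s\ge10$, $2^t\ge64K_0$ and $t^s\ge k$.

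\begin{claim}
For each $i\ge0$ there is a scheme $G_i$ with denominator $H_i$, tolerance at least $P_i^{-t}$, ratio $2^{t^i+6}$ and load $K_02^{6i(t-1)}$, which satisfies $g^2H_i\le1$.
\end{claim}

\begin{proof}
To obtain $G_0$, take the scheme of Lemma 1 and multiply all $y$-coordinates by $H_*/H_0$. The new $g$ and $\eta$ are constant multiples of $1/H_0$, so the requirements hold for large $s$.

Suppose that $G_i$ is given, and write $P=P_i$ and $H=H_i$. Let $G_{i,1}$ be $G_i$, regarded as a scheme of denominator $H_{i+1}=H^b$. For $1\le j<t$ let $G_{i,j+1}=G_{i,j}*G_i$. We show by induction on $j$ that $G_{i,j}$ is defined, has ratio $2^{jt^i+6}$ and load $K_02^{6(i(t-1)+j-1)}$, and satisfies
\begin{equation}\label{chain}
\eta\ge P^{-jb},\qquad w\ge\frac1{P^3H},\qquad (P^7H)^{-j}\le\sigma\le H^{1-j}.
\end{equation}
For $j=1$ this follows from (S1) and the properties of $G_i$.

Assume it for some $j<t$. We check (\ref{hyp}), with $G_{i,j}$ as the first factor. The first condition is a property of $G_i$. For the second, $K\le K_1$ and
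$$r_1K_1\le2^{t^{i+1}+6}K_02^{6t(i+1)}\le2^{8t^{i+1}}\le P.$$
For the third,
$$\sigma_1H_{i+1}\ge P^{sb-(s+7)t}=P^{2s^2}\ge P^9HP^{t}.$$
So Lemma 2 applies. It multiplies the tolerance by at least $P^{-(t+2s+12)}\ge P^{-b}$, and the other assertions for $j+1$ are immediate.

Finally, let $G_{i+1}=G_{i,t}$. Its tolerance is at least $P^{-tb}=P_{i+1}^{-t}$. By Lemma 2 and (\ref{chain}) for $j=t-1$, it has $g\le H^{2-t}$. Hence $g^2H_{i+1}\le H^{4+9s-s^2}\le1$.
\end{proof}

Choose $0\le i<s$ and $1\le j\le t$ with $k\le jt^i\le2k$, and consider $G_{i,j}$. It has ratio $2^{k+6}$. By (\ref{chain}),
$$\log_2\frac1\eta\le8jtb^{i+1}=8t^2\cdot jt^i\Big(1+\frac9s\Big)^{i+1}\le16e^9s^4k.$$
The boxes are disjoint by (S3). They lie in $[-1,1]^2$, and each has area $4\eta^2/g_v\ge4\eta^2$. Therefore $|L|\le|V|\le\eta^{-2}$.

Forget the spare lines. Add copies of $y=3$ or of $y=-3$ to $L$ until every mark has equally many lines above and below it. The total number $q$ of lines is even and at most $2|L|$.

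Let $Q_0=\lceil4q/\eta\rceil$. Increase the slope of the $h$-th line by at most $q/Q_0\le\eta/4$, so that it becomes $x_h/Q_0$ for an integer $x_h\equiv h\pmod q$. Change the intercepts by at most $\eta/4$, so that no three lines are concurrent.

Over $[-1,1]$, each line has moved by at most $\eta/2$. At the leftmost and rightmost points of $B_v$, the two lines of $v$ were $2\eta$ apart, in opposite orders. So they still cross inside $B_v$, and by (S2) no other line has changed sides. Thus we have at least $|V|\ge2^kq$ middle vertices.

Dualize, and multiply the $x$-coordinates by $Q_0$. The lemma follows with $Q=Q_0+q=O(\eta^{-3})$. \hfill$\Box$

\section{Third construction}

We describe the construction for all $d\ge2$, since the next section uses it too. Distances are now Euclidean. Fix $\gamma'$ with $\Delta_d^{-1/d}<\gamma'<\gamma$, let $n\equiv d\pmod2$ be large, and put
$$R=\frac{\gamma'n^{1/d}}2,\qquad k=\Big\lceil\frac{2\log n}{(\log\log n)^4}\Big\rceil .$$
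Let $(x_1,y_1),\dots,(x_q,y_q)$ be the points given by Lemma 3. We have $\log Q=o(\log n)$, so $q\le Q\le R/4$. Also,
\begin{equation}\label{k}
2^k\big/n^{1/(\log\log n)^4}\to\infty .
\end{equation}

The ball of radius $R$ about the origin contains $(\Delta_d-o(1))(2R)^d$ points at mutual distances at least $1$. Remove the $O(R^{d-1})$ points whose first coordinate lies in $(-1/2,1/2)$. Keep the larger of the two remaining parts, and add its reflection in the origin. This gives a centrally symmetric set $Y$ with mutual distances at least $1$ and with $|Y|\ge(1+\alpha)n$, for some constant $\alpha>0$.

For a small constant $c>0$, choose $\lfloor cR^{d-1}\rfloor$ unit vectors $e$ such that all the vectors $\pm e$ are at mutual distances at least $4/R$. For each of these $e$ and each integer $0\le h<\lfloor R/(4q)\rfloor$, take a {\em block} of $2q$ points
$$\pm\rho_je,\qquad \rho_j=\lceil R/4\rceil+x_j+hq,\qquad 1\le j\le q.$$
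The line $\R e$ is the {\em axis} of the block.

By Lemma 3(b), the radii used on one ray are distinct integers in $[R/4,R]$. Points on different rays are at distance at least $1$, because $|\rho e-\rho'e'|^2\ge\rho\rho'|e-e'|^2$. There are $\Theta(n/q)$ blocks, with at most $cR^d/2$ points in total.

Delete from $Y$ all points within distance $1$ of a block point. Each block point causes $O(1)$ deletions, and $Y$ remains symmetric. If $c$ is small enough, then the blocks have at most $n/2$ points and $|Y|\ge(1+\alpha/2)n$. Delete further antipodal pairs from $Y$ until $Y$ and the blocks together have exactly $n+d-2$ points.

Rotate each block, and each antipodal pair of $Y$, very slightly about the origin, so that any $d$ of the lines that carry them are linearly independent. For each block, with unit vector $e$ on its new axis, choose a vector $e^*$ such that $e$, $e^*$ and any $d-2$ points from different pairs of $Y$ are linearly independent. For a small $\varepsilon>0$, replace the points of the block by
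$$\rho_je+\varepsilon^2(y_j+y_0)e^*\qquad\text{and}\qquad-\rho_je+(-1)^j\varepsilon e^*,\qquad 1\le j\le q.$$
The points of the first kind form an affine copy of the set in Lemma 3. We call its halving pairs the {\em good pairs} of the block. We choose $y_0$ so that no good pair is collinear with the origin.

With $n$ fixed, the line of a good pair stays within $O(\varepsilon^2)$ of the axis throughout the ball. So for small $\varepsilon$ it also splits the points of the second kind equally.

\begin{claim}\label{halve}
Let $\varepsilon$ be small enough. Let $\Pi$ be the hyperplane through a good pair and points $z_1,\dots,z_{d-2}$ from different pairs of $Y$. Then $\Pi$ contains no further point. It splits every block equally and separates the two points of every other pair of $Y$. The points $-z_1,\dots,-z_{d-2}$ lie on the same side of $\Pi$ as the origin.
\end{claim}

\begin{proof}
As $\varepsilon\to0$, the hyperplane $\Pi$ tends to the linear span of $e,z_1,\dots,z_{d-2}$, where $e$ belongs to the block of the good pair. This span contains no other axis and no other pair of $Y$. So $\Pi$ separates the two kinds of points in every other block, and the two points of every other pair.

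The span does not contain $e^*$ either. Hence $\Pi$ meets the plane of the block exactly in the line of the good pair. Thus it splits this block equally and misses the origin. The last assertion holds because the origin is the midpoint of $z_i$ and $-z_i$.
\end{proof}

Finally, perturb all points into general position, so slightly that Claim \ref{halve} remains true. All these changes can be made as small as we like. Since $\gamma'<\gamma$, we may assume that the diameter is at most $\gamma n^{1/d}$ times the smallest distance.

\head{Proof of Theorem 1.} For $d=2$ we have a $\gamma$-dense set of $n$ points. By Claim \ref{halve}, every good pair spans a halving line. There are $\Theta(n/q)$ blocks, each with at least $2^kq$ good pairs. This gives $\Omega(2^kn)$ halving lines, and the theorem follows from (\ref{k}). \hfill$\Box$

\section{Construction in the space}

\noindent{\bf Proof of Theorem 2.} Take the $n+d-2$ points of the previous section, and reserve $d-2$ pairs of $Y$. Since $|Y|\ge n/2$, there are $\Omega(2^kn^{d-1})$ hyperplanes as in Claim \ref{halve} that use no reserved point. Each of them has an excess of exactly $d-2$ points on the side of the origin, and separates the two points of each reserved pair.

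Delete one point from each reserved pair, independently at random. With probability $2^{-(d-2)}$, all the deleted points lie on the same side of a given hyperplane as the origin, and then the hyperplane becomes halving. So some choice leaves a $\gamma$-dense set of $n$ points with $\Omega(2^kn^{d-1})$ halving hyperplanes. Now apply (\ref{k}). \hfill$\Box$

\head{Remark.} The constant $\Delta_d^{-1/d}$ cannot be lowered. Let $n$ points have smallest distance $1$ and diameter $2R$, and fix $\varepsilon>0$. For a large constant $\rho$, every ball of radius $\rho$ contains at most $(\Delta_d+\varepsilon)(2\rho)^d$ of them. By the isodiametric inequality, the $\rho$-neighborhood of the set has at most the volume of a ball of radius $R+\rho$. Averaging over the centers of the balls gives $n\le(\Delta_d+\varepsilon)(2R+2\rho)^d$.

\section{Construction with pseudolines}

Pseudolines can be shared among copies without any arithmetic condition. As a result, a grid of constant size suffices at every step.

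\head{Definition 2.} A {\em walk} with positive integer {\em capacities} $R_1,\dots,R_p$ is a sequence of distinct integer vectors $z$, with $0\le z_a\le R_a$, that all have the same coordinate sum and satisfy the following {\em sign condition}. When an earlier vector is subtracted from a later one, all positive coordinates precede all negative ones.

The {\em length} of the walk is the number of vectors, and its {\em size} is $\sum_aR_a$. Its {\em roughness} is
$$\sum_{a\le p}\frac1{R_a}+\sum_{a<p}\epsilon_a,\qquad\text{where}\quad\epsilon_a=\max_z\Big|\frac{z_{a+1}}{R_{a+1}}-\frac{z_a}{R_a}\Big|.$$

The next claim is a case of the well-known correspondence between strongly separated sets and wiring diagrams \cite{LZ98}.

\begin{claim}\label{wires}
Suppose that there is a walk of length $m$ and size $n$. Then for every even $N\ge2n$, some simple arrangement of $N$ pseudolines has at least $m-1$ middle vertices.
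\end{claim}

\begin{proof}
Split $\{1,\dots,n\}$ into consecutive intervals of lengths $R_1,\dots,R_p$. Encode $z$ by the set that contains the first $z_a$ elements of the $a$-th interval, for each $a$. Add $N-n$ further elements, each to all of the sets or to none, to obtain distinct sets $S_1,\dots,S_m$ of size $N/2$. For $i<j$, every element of $S_j\setminus S_i$ is smaller than every element of $S_i\setminus S_j$.

Start with $N$ wires, in the order $N,\dots,1$ from bottom to top. For $i=1,\dots,m$, bring the wires of $S_i$ to the bottom by adjacent swaps, keeping the order within $S_i$ and within its complement.

Suppose that wires $x<y$ are first swapped in step $i$. Then $x\in S_i$ and $y\notin S_i$. A second swap would require $y\in S_j$ and $x\notin S_j$ for some $j>i$, which is impossible. So we can finish by sorting the wires, and every pair crosses exactly once. Each step after the first contains a swap of the positions $N/2$ and $N/2+1$.
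\end{proof}

Fix the scheme of Lemma 1. Let it have $n_0$ main lines, $m_0\ge128n_0$ marks and integer load $K_0$. Define the constants
$$\Theta=2(n_0+K_0m_0),\qquad A=128K_0,\qquad B=A\Theta,\qquad\Lambda=ABm_0.$$

\begin{claim}\label{step}
Suppose that there is a walk of length $m$, size $n$ and roughness at most $\Theta$. Then there is a walk of length $\Lambda m$, size at most $\Lambda n/2$ and roughness at most $\Theta$.
\end{claim}

\begin{proof}
Let $c_p=0$. For $a=p-1,\dots,1$, let $c_a$ be the least multiple of $1/R_a$ with $c_a\ge c_{a+1}+2\epsilon_a$. Then $c_1\le2\Theta$. For $0\le i<A$ and $0\le j<B$, let copy $(i,j)$ be the walk translated by the integer vector with coordinates
$$R_a(2j+1+ic_a).$$
Concatenate the copies in lexicographic order. All coordinates lie strictly between $0$ and the new capacities $4BR_a$, whose sum is $I=4Bn$. With these capacities, the roughness of the sequence is at most $(\Theta+Ac_1)/(4B)\le1$.

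The sign condition holds for this sequence. Indeed, take $z$ from copy $(i,j)$ and $z'$ from a later copy $(i',j')$. If $i=i'$, all coordinates of $z'-z$ are positive. If $i<i'$, then $(z'_a-z_a)/R_a$ is nonincreasing in $a$, because $c_a-c_{a+1}\ge2\epsilon_a$.

The coordinate sum is constant on each copy. It increases by $2n$ from $(i,j)$ to $(i,j+1)$. It decreases from $(i,B-1)$ to $(i+1,0)$, by at most $I$. So its total variation is at most $T=6ABn$.

Add a nondecreasing first coordinate $z_0$ and a nonincreasing last coordinate $z_{p+1}$, both with values in $[0,T]$, that cancel these changes. The sign condition is preserved. The pair $(z_0,z_{p+1})$ distinguishes the copies, so the $ABm$ extended vectors are distinct.

Now we insert this sequence at the marks of the fixed scheme. Take a coordinate of capacity $T$ for each main line, and a coordinate of capacity $I$ for each spare line. For each central line take a group of $p$ coordinates, with capacities $4BR_1,\dots,4BR_p$. Order these coordinates and groups by the slopes of their lines, breaking ties arbitrarily.

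Visit the marks from left to right, and at each mark $v$ run through the extended sequence. The blue line of $v$ gets the value $z_0$, its central line gets $(z_1,\dots,z_p)$, and its red line gets $z_{p+1}$. Every other coordinate equals its capacity if its line is below $v$, and equals $0$ otherwise.

By (S4) the coordinate sum is constant. The vectors are distinct, since the group of $v$ is strictly between $0$ and its capacities exactly when we are at $v$.

The sign condition is clear for two vectors at the same mark. Let $v$ be to the left of $v'$, and let $\kappa$ be the slope of $vv'$. From $v$ to $v'$, the coordinates of a line of slope less than $\kappa$ cannot decrease, and those of a line of slope greater than $\kappa$ cannot increase. The coordinates of a line of slope $\kappa$ change only if it contains both marks. There is at most one such line, and it is a main line, with a single coordinate. So we have a walk.

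Its length is $\Lambda m$, and its size is at most
$$n_0T+K_0m_0I\le\Big(\frac6{128}+\frac4{128}\Big)ABm_0n\le\Lambda n/2.$$
Counting a single coordinate as a group, there are at most $\Theta/2$ groups. Each group contributes at most $1$ to the roughness, and so does each boundary between two groups.
\end{proof}

\noindent{\bf Proof of Theorem 3.} Start from the walk that consists of the single vector $(0)$, with capacity $1$. Applying Claim \ref{step} $h$ times gives a walk of length $\Lambda^h$ and size at most $(\Lambda/2)^h$. For a large even $n$, take the largest $h$ with $2(\Lambda/2)^h\le n$. Claim \ref{wires} gives an arrangement of $n$ pseudolines with $\Omega(n^{1+c'})$ middle vertices, where $c'=\log2/\log(\Lambda/2)$. Any $0<c<c'$ will do. \hfill$\Box$

\head{Remark.} By Theorem 3, a proof of $f(n)\le n^{1+o(1)}$ would have to use a property of straight lines that pseudolines do not share. Whether $f(n)\ge n^{1+c}$ for some $c>0$ remains open, both for dense and for arbitrary point sets.

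\end{document}
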